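\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\BN{\mathbb N}
\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\calA{\mathcal A}
\def\calB{\mathcal B}
\def\calC{\mathcal C}
\def\calH{\mathcal H}
\def\calT{\mathcal T}
\def\a{\alpha}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\la{\lambda}
\def\pt{\partial}
\def\gr{\mathrm{gr}}
\def\rk{\mathrm{rk}}
\def\dist{\mathrm{dist}}
\def\GY{\mathrm{GY}}
\newcommand{\br}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{The 3D index of a closed 3-manifold and angle structures}
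\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gang and Yonekura proposed to define the 3D index of a closed 3-manifold
by a Dehn filling formula. We prove that when the filling slopes are longer
than $2\pi$, as measured by a strict angle structure, their series is the
graded Euler characteristic of a homology theory of the closed manifold,
and that this homology is finite dimensional in each degree. In particular,
the series is a topological invariant. The theorem applies to every
hyperbolic surgery on the $4_1$ knot, and to all but finitely many closed
hyperbolic 3-manifolds with volume below any given bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec.intro}

The 3D index of Dimofte--Gaiotto--Gukov \cite{DGG} starts from an ideal
triangulation $\calT$ of a 3-manifold $N$ with torus boundary, and
produces a $q$-series $I^\eta_\calT$ for each $\eta\in H_1(\pt N;\BZ)$.
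These series are lattice sums of products of the tetrahedron index
\begin{equation}
\label{eq.ID}
I_\Delta(m,e)=\sum_{n}(-1)^n
\frac{q^{\frac12n(n+1)-(n+\frac12e)m}}{(q)_n(q)_{n+e}},
\qquad (q)_n=\prod_{i=1}^n(1-q^i),
\end{equation}
where $1/(q)_n=0$ for $n<0$. Garoufalidis \cite{Ga} determined when the
sums converge; a strict angle structure is enough. The index was then
promoted to an invariant of cusped hyperbolic manifolds in \cite{GHRS,GK}.

Physics predicts an index for closed manifolds too. Gang and Yonekura
\cite{GY} proposed to compute it by writing a closed manifold $M$ as a Dehn
filling of $N$, and summing the series $I^\eta_\calT$ against an explicit
kernel. Celoria, Hodgson and Rubinstein \cite{CHR} proved this formula, for
suitable triangulations, when at least one cusp is left unfilled. For closed
$M$ their computations suggest that the result depends on $M$ alone, and
they point out that a mathematical definition of the closed index is
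missing. The difficulty is that a comparison of two surgery descriptions
leads to a double series which need not converge absolutely.

In this paper we
\begin{itemize}
\item[(a)] define the 3D index of a closed 3-manifold, with no choices, as
the Euler characteristic of a homology theory of embedded surfaces,
whenever that homology is finite dimensional in each degree; see
Definition \ref{def.index};
\item[(b)] prove this finiteness, and the Gang--Yonekura formula, for
fillings longer than $2\pi$; see Theorem \ref{thm.main};
\item[(c)] show that the index of a cusped manifold counts the generators
of a module over a category of curves on its boundary; see Theorem
\ref{thm.cells}. This explains the Gang--Yonekura kernel: it is the
character of the solid torus.
\end{itemize}
We do not treat short slopes; see Question \ref{que.all}.

The homology theory is the blob homology of Morrison--Walker \cite{MW} for
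the surface skein theory of Bar-Natan, Asaeda--Frohman and Kaiser
\cite{BN,AF,Ka}. Hogancamp, Rose and Wedrich \cite{HRW} constructed dg
categories for surfaces with boundary as a layer of a categorified
Turaev--Viro theory, and conjectured a 3-dimensional layer. The relation
between Turaev--Viro sums and the series $I^0_\calT$ is due to
Frohman--Kania-Bartoszynska \cite{FKB} and Garoufalidis--van der Veen
\cite{GV}. Our estimates use the combinatorial area of Casson and Lackenby
\cite{La}, and our hypothesis is a simple form of Lackenby's $2\pi$
condition. The main new step, in Section \ref{sec.walls}, is to make such
estimates work for surfaces whose boundary is allowed to vary.

\section{Surface homology, angle structures and the 3D index}
\label{sec.results}

All 3-manifolds are compact and oriented. We set
$$
v=-q^{1/2},\qquad [n]=\frac{v^n-v^{-n}}{v-v^{-1}} .
$$

\subsection{Surface homology}
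\label{sub.homology}

A \emph{curve} is a closed 1-manifold, possibly disconnected or empty.
Given a 3-manifold $Y$ and a curve $\Ga\subset\pt Y$, consider unoriented
embedded surfaces $F\subset Y$ with $\pt F=\Ga$, decorated with dots. The
\emph{degree} of $F$ is $-\chi(F)$ plus twice the number of dots.
Bar-Natan's local relations say that a sphere is $0$, a dotted sphere is $1$,
a sheet with two dots is $0$, and a neck is the sum of its two once-dotted
compressions. Let $C(Y;\Ga)$ be the blob complex over $\BQ$ of these
relations. It has a homological grading, and a second grading by degree. We
write $v^j$ for a shift of degree by $j$.

We use the following properties, from \cite[Sec.~1.3 and Thm.~7.2.1]{MW}.
\begin{itemize}
\item[(B1)] $C$ is functorial for homeomorphisms, and takes disjoint unions
to tensor products.
\item[(B2)] For a ball, $C$ is equivalent to the skein module. This is
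$V^{\otimes\pi_0(\Ga)}$, where $V=v^{-1}\BQ\oplus v\BQ$ is spanned by a disc
and a dotted disc.
\item[(B3)] The complexes of $\Sigma\times I$ form an $A_\infty$ category,
whose objects are the 1-manifolds in the surface $\Sigma$ with given
endpoints. If $\Sigma\subset\pt Y$, the complexes of $Y$ form a module over
it. Gluing along $\Sigma$, including self-gluing, is the derived tensor
product over this category.
\end{itemize}
We treat these categories as dg categories, and compute all tensor products
by bar complexes. Reflection of $I$ identifies left and right modules. An
object is \emph{built from} some others if, up to equivalence, it has an
exhaustive increasing filtration whose quotients are homological shifts of
them. A complex \emph{vanishes in degree $d$} if its homology does. It is
\emph{locally finite} if its total homology is finite dimensional in each
degree, and zero in sufficiently negative degrees.

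\begin{definition}
\label{def.index}
Let $\calH_{h,d}(M)$ be the homology of $C(M;\emptyset)$ in homological
degree $h$ and degree $d$. If $M$ is closed and $C(M;\emptyset)$ is locally
finite, the \emph{3D index of $M$} is
$$
I_M(q)=\sum_{h,d}(-1)^h v^d\dim\calH_{h,d}(M)\in\BZ((q^{1/2})).
$$
\end{definition}

By (B1), both $\calH(M)$ and $I_M$ are topological invariants.

\subsection{The Dehn filling formula}
\label{sub.GY}

Let $N$ be connected with boundary $T=T_1\sqcup\dots\sqcup T_r$ a union of
tori, and let $\calT$ be an ideal triangulation of $N$ with a strict angle
structure. We truncate the tetrahedra, so that $T$ is triangulated.

We recall the index in the form given in \cite{GHHR}. A \emph{$Q$-normal
class} $S$ assigns quadrilateral coordinates $x^\Delta\in\BZ^3$ to each
tetrahedron $\Delta$, subject to the $Q$-matching equations. These
equations say that the sides of the quadrilaterals define a 1-cycle on $T$,
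and $\pt S\in H_1(T;\BZ)$ is the class of that cycle. The formal Euler
characteristic is $\chi(S)=-\frac1\pi\sum\beta^\Delta\cdot x^\Delta$, where
$\beta$ is a generalized angle structure with vanishing peripheral rotational
holonomy. Then
\begin{equation}
\label{eq.index}
I^\eta_\calT=\sum_{\pt S=\eta}v^{-\chi(S)}\prod_\Delta J(x^\Delta),
\qquad J(a,b,c)=v^{-b}I_\Delta(b-c,a-b),
\end{equation}
where each $x^\Delta$ is taken modulo $\BZ(1,1,1)$. Let $\bar I^\eta_\calT$
be the average of this series over the $2^r$ classes
$(\pm\eta_1,\dots,\pm\eta_r)$.

Choose a slope $\mu_i$ on each $T_i$, and let $N(\mu)$ be the closed manifold
obtained by filling along them. For $\eta_i\in H_1(T_i;\BZ)$ put
$$
K_i(\eta_i)=\begin{cases}
\frac12(v^k+v^{-k})&\text{if }\eta_i=k\mu_i,\\
\frac12&\text{if }\eta_i\cdot\mu_i=\pm2\text{ and $\eta_i$ is primitive},\\
-\frac12&\text{if }\eta_i\cdot\mu_i=\pm2\text{ and $\eta_i$ is not primitive},\\
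0&\text{otherwise},
\end{cases}
$$
and $K(\eta)=\prod_iK_i(\eta_i)$. The \emph{Gang--Yonekura series} is
\begin{equation}
\label{eq.GY}
\GY(\calT,\mu)=\sum_{\eta\in H_1(T;\BZ)}K(\eta)\,\bar I^\eta_\calT .
\end{equation}
Each $K_i$ is even. So this is the series of \cite{GY,CHR}, with terms that
differ by the signs of the $\eta_i$ collected together.

\subsection{Angle structures and long slopes}
\label{sub.long}

Normalize the strict angle structure so that the angles add up to $\pi$ at
each vertex of a tetrahedron, and to $2\pi$ around each edge. Let
$\a_0\le\pi/3$ be the smallest angle. For $\eta\in H_1(T;\BZ)$, let
$\|\eta\|$ be the least number of edges, with multiplicity, in a 1-cycle on
$T$ that represents $\eta$.

\begin{definition}
The filling $\mu$ is \emph{long} if $\a_0\|\mu_i\|>2\pi$ for $i=1,\dots,r$.
\end{definition}

\begin{theorem}
\label{thm.main}
If $M=N(\mu)$ is a long filling, then $\bigoplus_h\calH_{h,d}(M)$ is finite
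dimensional for all $d$, and zero for $d<0$. The series \eqref{eq.GY}
converges, and
$$
I_M(q)=\GY(\calT,\mu).
$$
\end{theorem}

The inequality cannot be weakened to $\a_0\|\mu_i\|\ge2\pi$; see Section
\ref{sub.41}.

\subsection{On the topological invariance of the Dehn filling formula}
\label{sub.invariance}

The first corollary is immediate. The two cusped manifolds in it may be
different, and may have different numbers of cusps.

\begin{corollary}
If two long fillings $N(\mu)$ and $N'(\mu')$ are homeomorphic, then
$\GY(\calT,\mu)=\GY(\calT',\mu')$.
\end{corollary}

Ideal triangulations with strict angle structures exist for all hyperbolic
link complements in $S^3$ \cite{HRS}, and for all cusped hyperbolic
manifolds by a recent theorem of Ge \cite[Thm.~1.1]{Ge}. We use the latter
only in the next corollary.

\begin{corollary}
For every $V_0$, all but finitely many closed oriented hyperbolic
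3-manifolds of volume at most $V_0$ are long fillings. Their 3D index
therefore exists, and is given by \eqref{eq.GY}.
\end{corollary}

\begin{proof}
By the theorem of J\o rgensen and Thurston \cite{Th}, any infinite sequence
of distinct such manifolds has a subsequence of fillings of one cusped
hyperbolic manifold, with all slopes tending to infinity. These fillings are
eventually long.
\end{proof}

\begin{question}
\label{que.all}
Is $C(M;\emptyset)$ locally finite for every closed hyperbolic $M$? If so,
does \eqref{eq.GY} equal $I_M$ whenever it converges?
\end{question}

\subsection{The module of a cusped manifold}
\label{sub.module}

Let $\calC$ be the category of $T$. By (B2) an inessential circle can be
replaced by $v^{-1}\oplus v$. So $\calC$ is generated by the
\emph{multicurves}, that is, the curves all of whose components are
essential. We write $\ga_i=\ga\cap T_i$, and we define $\|\ga\|$ by orienting
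the components on each torus coherently. Let $\br\ga_\eta$ be the number of
orientations of $\ga$ with homology class $\eta$. Consider the
$\calC$-modules
$$
X_N(\Ga)=C(N;\Ga),\qquad
X_\delta(\Ga)=C(T\times I;\ \delta\times0\cup\Ga\times1),
$$
where $\delta$ is a multicurve. Thus $X_\delta$ is the free module on
$\delta$.

\begin{theorem}
\label{thm.cells}
The module $X_N$ is built from free modules $v^dX_\delta$, finitely many
for each $d$, all of which satisfy
\begin{equation}
\label{eq.cellbound}
\a_0\|\delta\|\le2\pi d .
\end{equation}
Let $g_\delta\in\BZ[[v]]$ count the copies of $X_\delta$, weighted by $v^d$
and by their homological signs. Then
\begin{equation}
\label{eq.cellcount}
\sum_\delta g_\delta\,\br\delta_\eta=\bar I^\eta_\calT
\qquad\text{for all }\eta .
\end{equation}
\end{theorem}

Sections \ref{sec.properties}--\ref{sec.fg} prepare for the proofs of
Theorems \ref{thm.cells} and \ref{thm.main}, which are given in Section
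\ref{sec.proofs}.

\section{Properties of surface homology}
\label{sec.properties}

\subsection{Projectors}
\label{sub.proj}

The category of a disc with $2m$ marked points is generated by the
crossingless matchings. By (B2), the morphisms from $a$ to $b$ begin in degree
$$
\dist(a,b)=m-\#\{\text{circles in }a\cup b\},
$$
which is positive unless $a=b$. Replacing $a$ by $b$ in a closed diagram
changes the number of circles by at most $\dist(a,b)$.

We use the categorified Jones--Wenzl projectors $P_n$ of Cooper--Krushkal.
They are unique up to homotopy, and have the following properties
\cite{CK,Ho}. Here $e_1,e_2,\dots$ are the Temperley--Lieb generators.
\begin{itemize}
\item[(P1)] $P_n$ contains the identity diagram once, as a subcomplex. Every
other term is $v^jD$, where the diagram $D$ has a turnback and
$j\ge\dist(1,D)$. There are finitely many terms for each $j$.
\item[(P2)] $P_n$ composed with a turnback is contractible. Hence
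$P_nP_n\simeq P_n$. The Euler characteristic of $P_n$ is the Jones--Wenzl
idempotent for the loop value $[2]$.
\item[(P3)] $P_{n+1}$ is built from the complexes
$v^l(P_n\sqcup1)e_ne_{n-1}\cdots e_{n-l+1}$ for $0\le l\le n$, followed by
further copies of the same diagrams with shifts $v^j$, $j>n$. The map from
the term $l=1$ to the term $l=0$ is a saddle.
\end{itemize}
From (P1) we get the following estimate, which we use repeatedly.
\begin{itemize}
\item[(P4)] If projectors are inserted in a curve with $\ell$ components on
the boundary of a ball, the resulting complex is locally finite and vanishes
in degrees below $-\ell$.
\end{itemize}

Projectors compute quotient categories. Let $\calB'\subset\calB$ be a full
subcategory. Suppose that each object $b$ maps to a complex of objects
$b^\perp$, that the cone is built from $\calB'$, and that
$\calB(b',b^\perp)\simeq0$ for $b'\in\calB'$. Then the dg quotient \cite{Dr}
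has morphisms $\bar\calB(a,b)\simeq\calB(a,b^\perp)$, and for modules $Z,Z'$
we have
\begin{equation}
\label{eq.quot}
\mathrm{Cone}\bigl(Z\otimes_{\calB'}Z'\to Z\otimes_\calB Z'\bigr)
\simeq\bar Z\otimes_{\bar\calB}\bar Z',\qquad \bar Z(b)=Z(b^\perp).
\end{equation}
This equivalence is natural in $(\calB,\calB',Z,Z')$.

\subsection{Subdivisions and states}
\label{sub.states}

From now on $(Y,X)$ denotes either $(N,X_N)$ or $(T\times I,X_\delta)$. In
the second case $T$ means $T\times1$. In both cases $T$ is
$\pi_1$-injective; for $N$ see \cite{La}. The manifold $Y$ is divided into
\emph{cells}, which are truncated tetrahedra or triangular prisms. By
\emph{edges} and \emph{faces} we mean those that do not lie in $\pt Y$. A face
has \emph{long sides} on the edges and \emph{short sides} on $\pt Y$.

A \emph{subdivision} of $N$ is obtained by inserting in each tetrahedron $k$
parallel copies of each of its four hexagons, near that hexagon, so that the
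copies match across faces. Copies of two different hexagons cross in a new
edge, and no three copies meet. All cells are balls, and all faces are
hexagons or rectangles. Each new edge is joined to an original one by a chain
of rectangles.

Cut a triangle of $T$ into three quadrilaterals meeting at its center. Up to
isotopy, the subdivision draws a $k\times k$ grid on each of them. So any path
in $T$ can be approximated by short sides of a subdivision. A subdivision of
$T\times I$ is the product of such a grid with $I$.

Fix a subdivision, possibly the trivial one, and a curve $\Ga\subset T$
transverse to it. Fix also some disjoint arcs inside short sides, called
\emph{bricks}, and insert a projector in $\Ga$ across each brick.

\begin{definition}
A \emph{state} is a surface $F\subset Y$ with boundary $\Ga$ (and $\delta$, if
$Y=T\times I$) which meets the cells in discs and the faces in arcs, such that
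no arc has both ends on one long side or on one brick. Its \emph{weight} $w$
records the number $w_e$ of points of $F$ on each edge $e$. A
\emph{corner arc} joins a short side to an adjacent long side.
\end{definition}

An arc that starts on a long side of a rectangle ends on the opposite side or
on $\pt Y$. It follows that a state has no component in the interior of an
original cell. It also follows that it meets the original faces in arcs, none
with both ends on one long side.

\subsection{The weight filtration}
\label{sub.filtration}

Let $\calA$ be the category of an annulus. It is generated by the objects
$o^j$, consisting of $j$ copies of the core. Cut the thickened annulus along
a rectangle, and use the reduced bar complex. This shows that $\calA$ is
nonnegatively graded. Its degree zero part has homological degree zero, and is
spanned by unions of annuli. Since a torus evaluates to $2$, this part is the
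Temperley--Lieb category with loop value $2$, which is semisimple over $\BQ$.

Let $E$ be a finite set of disjoint proper arcs in $Y$, with ends off the
boundary curves, and let $Y^\circ$ be their exterior. By (B3), $X(\Ga)$ is the
tensor product, over one copy of $\calA$ for each $e\in E$, of the module of
$Y^\circ$ with the modules of the 2-handles. For $w\in\BN^E$, let $F_w$ be
the subcomplex of the bar complex that uses only the objects $o^j$ with
$j\le w_e$ at $e$, and put
$$
\gr_w=F_w\Big/\sum_{w'<w}F_{w'} .
$$
Letting one $w_e$ tend to infinity gives the filtration of
$E\setminus\{e\}$.

\begin{proposition}
\label{prop.states}
Let $E$ be the set of all edges of a subdivision. Then $\gr_w$ is locally
finite. It vanishes in degree $d$ unless there is a state $F$ of weight $w$
with $-\chi(F)\le d$.
\end{proposition}

\begin{proof}
Let $S_j$ be $o^j$ with $P_j$ inserted. For $i<j$ the complex $\calA(o^i,S_j)$
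is acyclic, since every matching on the cutting rectangle has a turnback on
the projector. So \eqref{eq.quot} gives
\begin{equation}
\label{eq.gr}
\gr_w\simeq C\Bigl(Y^\circ;\Ga\cup\bigcup_eS_{w_e}\Bigr)
\otimes_{\bigotimes_eR_{w_e}}\bigotimes_eC(D^2\times I;S_{w_e}),
\qquad R_j=\calA(o^j,S_j).
\end{equation}

Now cut $Y^\circ$ along the faces. By (P2), each cell may be given its own
copy of every projector that it touches. The cell modules then vanish on the
matchings that have an arc with both ends on a long side or on a brick. Call
the other matchings \emph{allowed}. By \eqref{eq.quot}, we may replace the
category $\calB$ of each face by its quotient $\bar\calB$, whose objects are
the allowed matchings. Here $\bar\calB(a,b)=\calB(a,Pb)$, where $P$ stands for
all the projectors around the face. By (P1) this complex is locally finite and
begins in degree at least $\dist(a,b)$. For $a=b$ its degree zero part is
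$\BQ$.

So the reduced bar complex is locally finite. Consider one of its terms, and
take the first matching in the chain on each face. These matchings bound
$\ell$ discs in the cells, and have $m$ arcs in total. By (P4), and the
property of $\dist$ noted above, the term has degree at least $m-\ell$.

The same argument for the thickened annulus shows that $R_j$ is locally finite
and nonnegatively graded, with degree zero part $\BQ$. By (P4), the 2-handle at
$e$ has degree at least $-w_e$. Hence the reduced bar complex of
\eqref{eq.gr} is locally finite, and each term has degree at least
$m-\ell-\sum w_e$. This is $-\chi(F)$ for the state $F$ given by the
matchings.
\end{proof}

The Euler characteristic of a bar complex is computed by the inverse Gram
matrix of the category. In particular $\chi(R_j)=1$. So, when there are no
bricks, the proof also shows that
\begin{equation}
\label{eq.TV}
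\chi(\gr_w)=\prod_e[w_e+1]\ \sum\
\frac{\prod_{\text{cells}}(\text{Temperley--Lieb evaluation})}
{\prod_{\text{faces}}(\text{squared norm})} .
\end{equation}
The sum runs over an orthogonal basis of the Temperley--Lieb space of each
face, with Jones--Wenzl idempotents on its long sides.

\section{Walls and the degree}
\label{sec.walls}

The complex $X_N(\ga)$ can have homology of small degree even if $\ga$ is
very long, because of boundary-parallel annuli. In this section we remove
that homology by inserting many staggered projectors in $\ga$.

\subsection{Walls}
\label{sub.walls}

Fix a multicurve $\ga$ and an integer $d\ge0$, and put $s=6d+2$. For each $i$
with $\ga_i\ne\emptyset$, choose an integer $m_i\ge1$, and a slope $c_i$
whose intersection number $n_i$ with $\ga_i$ is positive. Take $m_is$ parallel
copies of $c_i$, each meeting $\ga_i$ in $n_i$ points. We call them
\emph{walls}. The points cut each wall into $n_i$ \emph{gaps}.

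Fix an arc of $\ga_i$ that crosses each wall once. On each wall choose a brick
that contains all $n_i$ points and is interrupted in a gap next to the fixed
arc. We take this \emph{open gap} to lie alternately to the left and to the
right of the fixed arc. Let $B\ga$ be the complex of curves obtained by
inserting $P_{n_i}$ across every brick. When we apply Proposition
\ref{prop.states} to $B\ga$, we first isotope so that the walls are unions of
short sides of a subdivision, with each brick inside one short side.

Write $\ga'\preceq\ga$ if $\ga'$ is obtained from $\ga$ by deleting pairs of
parallel components.

\begin{lemma}
\label{lem.test}
Apart from one copy of $\ga$, the complex $B\ga$ consists of shifted
multicurves $v^j\ga'$ with either $j>0$, or $j=0$ and $\ga'\prec\ga$.
Consequently, if a module $Z$ vanishes in degrees below $d$, and $Z(\ga')$
vanishes in degree $d$ for all $\ga'\prec\ga$, then
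$Z(\ga)_d\simeq Z(B\ga)_d$.
\end{lemma}

\begin{proof}
Take a term other than $\ga$, and remove its inessential circles. By (P1),
each resulting summand $v^j\ga'$ is joined to $\ga$ by a surface in
$T\times I$ with $-\chi\le j$, every component of which meets $\ga$. No
component is a disc, so $j\ge0$. If $j=0$ then all components are annuli, so
$\ga'\preceq\ga$. The term has a turnback at some brick, so $\ga'$ can be
isotoped to meet that wall in fewer than $n_i$ points. Hence $\ga'\ne\ga$.
\end{proof}

A \emph{return arc} at a wall is a properly embedded arc in a state which is
homotopic in $Y$, rel endpoints, to the open gap of that wall.

Return arcs arise as follows. Let $c\times I$ be an annulus over a wall $c$,
made of parts of faces, and suppose that a state meets it in an arc with both
ends on $\ga$. An innermost such arc encloses a single gap. If that gap were
inside the brick, the arc would lie in one face, since it never turns back at
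an edge. States have no such arcs. So it is a return arc.

\begin{lemma}
\label{lem.return}
Let $F$ be a state for $B\ga$ with $-\chi(F)\le d$, all of whose components
have $\chi\le0$. Then $F$ does not contain disjoint return arcs at $s$
consecutive walls.
\end{lemma}

\begin{proof}
Suppose it does, and cut $F$ along them. Give a piece with $k$ sides on the
cuts the \emph{defect} $k/2-\chi$. The defects add up to $-\chi(F)$. No piece
is a disc with $k=1$, since a gap is not homotopic into $\ga$. So a piece is
either a rectangle, of defect zero, or has defect at least $k/6$.

The fixed arc of $\ga$ contains $s-1$ segments that join consecutive return
arcs. None of them lies in a rectangle. Indeed, lift the segment and the two
open gaps to the universal cover of $T_i$. The far ends of the gaps lie on
opposite sides of the lifted component of $\ga$, so no arc of $\ga$ joins
them. A piece with $k$ sides on the cuts contains at most $k$ of the segments.
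Therefore $s-1\le6d$, a contradiction.
\end{proof}

\subsection{Calibrated walls}
\label{sub.calibrated}

The boundary matrix of an oriented triangulated surface is totally unimodular.
So linear programming duality gives
$$
\|\eta\|=\max\{\omega(\eta):\ \omega\text{ is a 1-cocycle on $T$ with values
in }\{-1,0,1\}\}.
$$
In particular $\|\cdot\|$ is a norm.

For $\ga_i\neq\emptyset$ choose such a cocycle $\omega_i$ on $T_i$ with
$\omega_i(\ga_i)=\|\ga_i\|$. Its class is $m_i$ times the dual of a slope
$c_i$, so $\|\ga_i\|=m_in_i$. On the corresponding infinite cyclic cover,
write $\omega_i=d\theta$, with $\theta$ integral at the vertices and linear on
the triangles. For $k\in\BZ$, take the essential component of
$\theta^{-1}(k+\frac12)$ nearest to the end where $\theta\to-\infty$. These
curves occur in the order of $k$, and project to $m_i$ disjoint copies of
$c_i$. Replace each of them by a group of $s$ nearby parallel walls. We call
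these walls \emph{calibrated}. A lifted wall of the $k$th group meets only
triangles whose vertices have $\theta\in\{k,k+1\}$.

\subsection{The degree estimate}

\begin{proposition}
\label{prop.degree}
Let $\ga$ be a multicurve.
\begin{itemize}
\item[(a)] Every component of a state with boundary $\ga$ on $T$ has
$\chi\le0$. Hence $X(\ga)$ vanishes in negative degrees.
\item[(b)] If some $\delta_i$ has intersection number less than $n_i$ with
$c_i$, then $X_\delta(B\ga)$ vanishes in degrees at most $d$.
\item[(c)] If the walls are calibrated and $\a_0\|\ga\|>2\pi d$, then
$X_N(B\ga)$ vanishes in degrees at most $d$.
\end{itemize}
\end{proposition}

\begin{proof}
By Proposition \ref{prop.states} it suffices to study a state $F$.

Let $Y=T\times I$. No component is a disc, since $\ga$ and $\delta$ are
essential. A closed component projects to a torus as a branched cover. This
proves (a). In (b), put $\delta$ in minimal position with the walls. Over each
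wall in $T_i$ some arc must have both ends on $\ga$. So there is a return arc
at each of these walls, and Lemma \ref{lem.return} gives $-\chi(F)>d$.

Now let $Y=N$. We split $F$ into a part in a collar and a part to which the
angle structure applies.

\smallskip\noindent\textbf{Step 1: the splitting.}
Start with a copy $T'$ of $T$ just inside $N$. The part of a face or edge
beyond $T'$ will be called \emph{inner}. We push $T'$ inwards by two moves.
If an inner face has an innermost arc with both ends on one short side, push
$T'$ across the disc that it cuts off. If it has an innermost corner arc, push
$T'$ across the triangle that it cuts off. In the other faces around the same
edge, the second move transfers the end of one arc from the long side to the
short side.

The second move reduces the number of points on the inner edges. The first
keeps this number and reduces the number of inner arcs. So the process stops.
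The region between $T$ and $T'$ is still a product, in which the faces are
vertical.

Let $F''$ be the part of $F$ in this region, together with those components
of the inner part that are discs disjoint from all faces. Let $F'$ be the rest
of $F$. Each move attaches material to what was already there, so every
component of $F''$ contains a component of $\ga$. Hence every component of
$F''$ has $\chi\le0$.

\smallskip\noindent\textbf{Step 2: the inner part.}
Every arc of $F'$ in a rectangle joins opposite sides. Every arc in a hexagon
joins two different long sides, two different short sides, or a short side and
the opposite long side. Therefore the same holds in the original hexagons. For
the rest of this step we use the original cells only.

Label each point of $\pt F'$ on a short side $b$ by an endpoint of $b$, as
follows. If the arc starting there ends on a short side, it is parallel to a
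long side, and we take the endpoint of $b$ on that long side. Otherwise we take
either endpoint. An arc of $\pt F'$ in a triangle of $T'$ is \emph{moving} if
the labels of its ends are different corners of the triangle.

Let $Q$ be a component of the intersection of $F'$ with a tetrahedron. Give
$Q$ the exterior angle $\pi-\a$ at an edge of angle $\a$, and $\pi/2$ at each
corner on $T'$. Its \emph{area} is the sum of its exterior angles minus
$2\pi\chi(Q)$. By Gauss--Bonnet the areas add up to $-2\pi\chi(F')$. Suppose
$Q$ has $k$ arcs on $T'$. We claim that its area is at least $\a_0$ times the
number of those that are moving.

If $Q$ is not a disc, its area is at least $k\pi$. Let $Q$ be a disc. Then
$\pt Q$ is not contained in one triangle of $T'$. Otherwise, by the
description of the arcs, $Q$ would miss all faces of the subdivision, and so
would belong to $F''$. Note that the exterior angles at two long sides of one
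face add up to at least $\pi+\a_0$. There are four cases.
\begin{itemize}
\item If $k\ge3$, the area is at least $(k-2)\pi\ge k\a_0$.
\item If $k=2$ and $Q$ meets an edge of angle $\a$, the area is at least
$\pi-\a\ge2\a_0$. If it meets no edge, its two arcs in faces are parallel to
the same edge. Then the area is zero and neither arc on $T'$ is moving.
\item If $k=1$, the two arcs that leave $T'$ end on opposite long sides, and
cannot end at the same point. So $Q$ also has an arc between two long sides,
and the area is at least $\a_0$.
\item If $k=0$, then $Q$ is either a normal triangle, of area zero, or has
$l\ge4$ corners and area at least $l\a_0/2$.
\end{itemize}
This proves the claim. In particular every component of $F'$ has $\chi\le0$,
which proves (a). Moreover
\begin{equation}
\label{eq.inner}
2\pi|\chi(F')|\ge\a_0\,\#\{\text{moving arcs}\}.
\end{equation}

\smallskip\noindent\textbf{Step 3: the collar.}
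Suppose the walls are calibrated and $-\chi(F)\le d$. By Lemma
\ref{lem.return}, each group contains a wall over which no arc of $F''$ has
both ends on $\ga$. Choose one such wall in each group. Over the chosen walls
there are $\sum m_in_i=\|\ga\|$ arcs of $F''$ that run from $\ga$ to $\pt F'$.

Cut $F''$ along these arcs. Each piece has an even number $k$ of sides on the
cuts, and has defect at least $k/4$ unless it is a rectangle. Call a maximal
sequence of arcs joined by rectangles a \emph{band}. A band that does not close
up has two end sides, both on pieces that are not rectangles. So there are at
most $2|\chi(F'')|$ such bands.

The side of a rectangle on $\ga$ joins the chosen walls of two consecutive
groups. So a band with $l$ arcs contains a path in $\pt F'$ which lifts to a
path from a wall of the $k$th group to a wall of the $(k+l-1)$st group. The
values of $\theta$ at the first and last labels on this path differ by at
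least $l-2$. A moving arc changes $\theta$ by at most one, and the other arcs
do not change it. So the path contains at least $l-2$ moving arcs. In the
same way, a band that closes up contains at least $l$. Hence
$$
\#\{\text{moving arcs}\}\ge\|\ga\|-4|\chi(F'')| .
$$
Since $4\a_0<2\pi$, this and \eqref{eq.inner} give
$\a_0\|\ga\|\le2\pi|\chi(F)|\le2\pi d$. This proves (c).
\end{proof}

\section{Finite generation}
\label{sec.fg}

The complex $X(B\ga)$ need not be locally finite, because a surface can contain
any number of boundary tori, or spin any number of times around $T$. We show
that these are the only reasons.

If $\ga_i=\emptyset$, put $n_i=1$, and let $t_i$ be the operator that adds a
torus parallel to $T_i$. If $\ga_i\ne\emptyset$, let $\tau_i$ be the Dehn twist
of a collar of $T_i$ in the direction $c_i$, and put $t_i=\tau_i+\tau_i^{-1}$.
These operators are supported in disjoint collars. So they commute on
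homology, and they act naturally on $Z(\ga)$ and $Z(B\ga)$ for every module
$Z$.

Let $E$ be the set of original edges, and let $\la_i$ be the weight of a torus
parallel to $T_i$. The $\la_i$ are linearly independent. For a curve $\Ga$
define
\begin{equation}
\label{eq.D}
D_X(\Ga)=\sum_{w\in\BZ^E/\sum\BZ\la_i}\ \lim_{k_1,\dots,k_r\to\infty}
\chi\bigl(\gr_{w+\sum k_i\la_i}X(\Ga)\bigr),
\end{equation}
and extend $D_X$ to complexes of curves by taking Euler characteristics. The
limits are evaluated in Appendix \ref{sec.limit}.

\begin{proposition}
\label{prop.fg}
For $j\le d$, the homology of $X(B\ga)_j$ is finitely generated over
$\BQ[t_1,\dots,t_r]$. The alternating sum of its ranks is the coefficient of
$v^j$ in $n_1\cdots n_r\,D_X(B\ga)$.
\end{proposition}

The proof takes the rest of this section.

\subsection{States of large weight}

Let $b$ be a short side, oriented from $x$ to $x'$. For a state, let
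$\sigma(b)$ be the number of corner arcs from $b$ to the edge at $x'$, minus
the number to the edge at $x$. Thus $|\sigma(b)|\le|b\cap\Ga|$. Number the
points on these two edges starting from $x$ and $x'$. An arc parallel to $b$
joins the $p$th point at $x$ to the $(p+\sigma(b))$th point at $x'$.

\begin{lemma}
\label{lem.deep}
Fix a subdivision, a curve $\Ga$ and $d\ge0$. There is a constant $C$ with the
following properties. Every state with $-\chi\le d$ has $\chi\le C$, and its
weight is within $C$ of $\sum k_i\la_i$ for some $k_i\in\BN$. If $k_i$ is large
enough, then $\sigma$ is a cocycle on $T_i$.
\end{lemma}

\begin{proof}
The weights on the two long sides of a rectangle differ by at most the number
of boundary points on its short sides. This proves the claim about weights for
$T\times I$. For $N$ it reduces the claim to the original edges.

Compute areas as in Step 2 above, now for $F$ itself. Replacing the pieces of
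$F$ by discs with the same boundary curves does not increase the total area. A
bounded number of these curves meet $T$, and each of them has area at least
$2\a_0l-2\pi$, where $l$ is its number of points on edges. Each of the others
is a triangle, or has area at least $l\a_0/2$. So the curves that are not
triangles have bounded total length. Hence the numbers of triangles at
adjacent triangles of $T$ differ by a bounded amount. The claim about weights
follows.

It follows that all but $O(1)$ arcs are among the first $k_j$ arcs parallel to
a short side on some $T_j$. So all but $O(1)$ discs of $F$ are parallel to a
polygon of some $T_j$, with at most $k_j$ discs assigned to each polygon. If
the sum of $\sigma$ around a polygon is not zero, the arcs around it form a
spiral, and it has no such discs. Now compare the numbers of points, arcs and
discs of $F$ with those of a union of $k_j$ tori at each $T_j$. We get
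$\chi(F)\le O(1)$ always, and $\chi(F)\le O(1)-k_i$ if $\sigma$ is not a
cocycle on $T_i$.
\end{proof}

By Proposition \ref{prop.states} and Lemma \ref{lem.deep}, the weights $w$ for
which $\gr_wX(B\ga)$ does not vanish in degrees at most $d$ lie in finitely
many cosets of $\sum\BZ\la_i$. We say that a weight in these cosets is
\emph{deep at $T_i$} if its coordinate $k_i$ is sufficiently large.

\begin{lemma}
\label{lem.stable}
Put $u_i=n_i\la_i$. The operator $t_i$ on $X(B\ga)$ lifts to a map of filtered
complexes $F_w\to F_{w+u_i}$. If $w$ is deep at $T_i$, the induced map
$\gr_w\to\gr_{w+u_i}$ is an equivalence in degrees at most $d$.
\end{lemma}

We prove this separately for the two kinds of operator.

\subsection{Adding a torus}

The next lemma adapts the stabilization arguments of Armond \cite{Ar} and
Rozansky \cite{R1}.

\begin{lemma}
\label{lem.loop}
Consider a curve with projectors on the boundary of a ball. Suppose that a
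disc region is surrounded by $k\ge1$ parallel circles, and that every projector
on the innermost circle contains all $k$ of them. Add a new circle inside the
region, and include it in those projectors, of which we assume there is at
least one. Let $\ell$ be the new number of circles. Then the cone of the map
that adds an undotted disc vanishes in degrees below $k-\ell$.
\end{lemma}

\begin{proof}
Expand one projector on the new circle by (P3). A term with shift $v^j$,
$j>k$, and with $l$ letters has degree at least $k-\ell$. Indeed $j\ge l$, each
of the first $k$ letters merges two circles, and each later letter adds at most
one circle; now apply (P4). So we may ignore these terms.

Suppose the new circle passes through another projector. The terms with
$1\le l\le k$ have a turnback that runs along the parallel circles into the
next projector, so they are contractible. Thus we may replace $P_{n+1}$ by
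$P_n\sqcup1$. Repeat this until the new circle meets only one projector, and
expand that one. The terms with $2\le l\le k$ now have a turnback on $P_n$, so
they are contractible. Let $L$ be the original complex. The terms $l=1,0$ form
the cone of the saddle $vL\to L\otimes V$. The component of the saddle along
the dotted disc is the identity. So the cone is equivalent to the undotted
summand.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.stable} when $\ga_i=\emptyset$]
Adding the torus adds a circle at each end on $T_i$ of the annulus around each
edge. So it maps $F_w$ to $F_{w+\la_i}$. It also adds an arc along each short
side on $T_i$, and for deep $w$ this is a bijection on allowed matchings.

The reductions in the proof of Proposition \ref{prop.states} are natural. So
the map on $\gr_w$ is a map of iterated bar complexes, given on each tensor
factor by adding discs in a ball. These balls are the cells, the thickened
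faces, the 2-handles, and the thickened rectangles that compute the $R_j$. In
each of them, every new circle is surrounded by at least $k_i-O(1)$ parallel
circles. By Lemma \ref{lem.loop}, the cone on each factor begins at least
$k_i-O(1)$ degrees above the bound (P4). So the cone on $\gr_w$ begins in
degree at least $k_i-O(1)-\chi(F)$ for some state $F$. Since $\chi(F)\le C$,
this exceeds $d$ when $k_i$ is large.
\end{proof}

\subsection{Twisting}

\begin{proof}[Proof of Lemma \ref{lem.stable} when $\ga_i\ne\emptyset$]
We drop the index from $\tau_i,c_i,n_i,u_i$. We may assume that the ends of $E$
on $T_i$ lie on distinct circles parallel to $c$, disjoint from the walls. Take
two nearby parallel copies of $E$, displaced to opposite sides of these
circles. Let $E^+$ and $E^-$ be their images under $\tau$ and $\tau^{-1}$. Up to
a small isotopy, $\tau$ carries the pair $(E^-,E)$ to $(E,E^+)$. Filter by all
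three systems, with weights $(w^-,w,w^+)$.

Each $e\in E$ is joined to its copy $e^\pm$ by a rectangle. A short side $b$ of
this rectangle on $T_i$ goes once around in the direction $\pm c$, and meets
$\ga$ in $n$ points. Together with a path $b'$ disjoint from $\ga$, it forms a
loop homotopic to $\pm c$. The short sides that are not on $T_i$ miss the
boundary curves. After an isotopy of $Y$, we can choose a subdivision in which
these rectangles are unions of faces, and the walls and the paths $b'$ are
unions of short sides. Every state then satisfies
\begin{equation}
\label{eq.lip}
|w^\pm_e-w_e|\le u_e\qquad\text{for all }e\in E.
\end{equation}
By Proposition \ref{prop.states}, the condition that the weight on $E^\pm$ is
at most $w$ is therefore unchanged, up to equivalence, if we add the condition
that the weight on $E$ is at most $w+u$. Composing with $\tau^{\pm1}$ gives
filtered maps $F_w\to F_{w+u}$ that lift $\tau^{\pm1}$. Their sum lifts $t_i$.

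Consider a state with $-\chi\le d$ that is deep at $T_i$. All arcs that start
on a brick in $T_i$ are corner arcs. If they do not all go to the same side,
the two innermost ones are joined around the wall and form a return arc. By
Lemma \ref{lem.return} this cannot happen at every wall. Since $\sigma$ is a
cocycle, we get $\sigma(c)=\epsilon n$ with $\epsilon=\pm1$. Since
$\sigma(b')=0$, we get $\sigma(b)=\pm\epsilon n$. Hence
$$
(w^-,w^+)=(w-\epsilon u,\ w+\epsilon u).
$$

So in degrees at most $d$, the complex $\gr_w$ is built from two pieces
$G^\epsilon_w$. The piece $G^+_w$ is the subcomplex defined by $w^-\le w-u$,
and $G^-_w$ is the subcomplex defined by $w^+\le w-u$. Thus
$\gr_w\simeq G^+_w\oplus G^-_w$.

The homeomorphism $\tau^{-1}$ carries the piece with weights $(w,w+u)$ on
$(E,E^+)$ to the piece with the same weights on $(E^-,E)$. That is, it carries
$G^+_w$ to $G^+_{w+u}$. It carries $G^-_w$ to a piece of weight $w-u$ on $E$,
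which maps to zero in $\gr_{w+u}$. Symmetrically, $\tau$ carries $G^-_w$ to
$G^-_{w+u}$ and kills $G^+_w$. So their sum is an equivalence.
\end{proof}

\subsection{Proof of Proposition \ref{prop.fg}}

We work in degree $j$, and write $H$ for the homology of $X(B\ga)$. Order
$\BN^E$ first by total weight $|w|$ and then lexicographically. Let $F_{\le w}$
be the sum of the $F_{w'}$ with $w'\le w$ in this order. Let
$Z_w\subset H(\gr_w)$ be the image of $H(F_{\le w})$, and let $Z'_w\subset Z_w$
be the image of the kernel of $H(F_{\le w})\to H$. The order is translation
invariant, so both families of subspaces are preserved by the $t_i$.

By Lemma \ref{lem.stable}, the weights with $H(\gr_w)\neq0$ are covered by
finitely many sets $w_0+\sum_{i\in A}\BN u_i$, where $A\subset\{1,\dots,r\}$,
on which the $t_i$ with $i\in A$ are isomorphisms. On each such set
$\dim Z_w$ is bounded and monotone. By Dickson's lemma, for all but finitely
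many $w$ we have $Z_w=t_iZ_{w-u_i}$ for some $i$. The same holds for $Z'_w$.

Let $F_m$ be the part of total weight at most $m$, and let $H_m$ be the image of
its homology in $H$. Induction along the order now gives two conclusions.
First, there are finitely many classes $x$, of total weights $m_x$, such that
$H_m$ is spanned by the elements $t_1^{a_1}\cdots t_r^{a_r}x$ with
$m_x+\sum a_i|u_i|\le m$. So $H$ is finitely generated, and in each homological
degree
$$
\dim H_m=\frac{\rk H}{r!\prod|u_i|}\,m^r+O(m^{r-1}).
$$
Second, there is a constant $L$ such that the kernel of $H(F_m)\to H$ dies in
$H(F_{m+L})$. So this kernel has dimension at most
$\dim H(F_{m+L}/F_m)=O(m^{r-1})$.

On the other hand, by \eqref{eq.D}, $\chi(F_m)/m^r$ tends to the coefficient of
$v^j$ in $D_X(B\ga)$, divided by $r!\prod|\la_i|$. Comparing the leading terms
finishes the proof. \qed

\section{The 3D index of a Dehn filling}
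\label{sec.proofs}

\subsection{The degree zero part of the torus category}
\label{sub.degree0}

Suppose first that $T$ is one torus, and consider the multicurves of one slope,
including $\emptyset$. Cut $T\times I$ along a vertical annulus of that slope.
This expresses their morphism complexes as bar complexes over $\calA$. The
degree zero part of $\calA$ is semisimple. So the degree zero part of these
complexes has homological degree zero, and is the affine Temperley--Lieb
category. Its basis consists of the diagrams in an annulus with no
contractible loops.

Let $\ga$ have $n$ components. Filter the degree zero part of $X_\ga$ by the
number of through strands, as in \cite{GL}, and let $\Delta_\ga$ be the top
quotient. The lower layers are finite sums of modules $\Delta_{\ga'}$ with
$\ga'\prec\ga$. By induction, $\Delta_\ga$ has a finite resolution by one copy
of $X_\ga$ and some copies of $X_{\ga'}$ with $\ga'\prec\ga$. We use this
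resolution to regard $\Delta_\ga$ as a module over all of $\calC$. Then
\begin{equation}
\label{eq.standard}
\Delta_\ga(\ga)_0\simeq\Lambda_\ga,\qquad
\Delta_\ga(\ga')_0\simeq0\quad\text{unless }\ga\preceq\ga' .
\end{equation}
Here $\Lambda_\emptyset=\BQ[t]$, and for $n>0$ the ring $\Lambda_\ga$ is the
Laurent polynomial ring on the rotation of the $n$ strands.

For $\ga'$ of the same slope, \eqref{eq.standard} holds by construction. Let
$n>0$, and let $\ga'$ have another slope. Use walls for $\ga'$ that are parallel
to $\ga$. Then $\Delta_\ga(B\ga')_0\simeq0$ by Proposition
\ref{prop.degree}(b), and \eqref{eq.standard} follows from Lemma \ref{lem.test}
by induction on $\ga'$.

For several tori we take tensor products, and \eqref{eq.standard} still holds.
The ring $\Lambda_\ga$ is a localized polynomial ring. So a complex over it with
finitely generated homology is equivalent to a finite free complex.

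\subsection{Proof of Theorem \ref{thm.cells}}

We construct maps $X^{(d)}\to X_N$ whose cones vanish in degrees at most $d$.
The module $X^{(d)}$ will be obtained from $X^{(d-1)}$ by attaching finitely
many modules $v^dX_\delta$ that satisfy \eqref{eq.cellbound}. By Proposition
\ref{prop.degree}(a) we can start with $X^{(-1)}=0$, and attaching $v^dX_\delta$
does not affect degrees below $d$.

Assume $X^{(d-1)}$ is given. We write $Z$ for the cone at each stage. List the
finitely many multicurves with $\a_0\|\ga\|\le2\pi d$ in an order that refines
$\preceq$. Suppose $Z$ vanishes in degree $d$ on those before $\ga$. By Lemma
\ref{lem.test}, we have $Z(\ga)_d\simeq Z(B\ga)_d$. By Proposition
\ref{prop.fg}, applied to $X_N$ and to the free modules attached so far, its
homology is finitely generated over $\BQ[t_1,\dots,t_r]$.

Since $Z(\ga')_d\simeq0$ for $\ga'\prec\ga$, the complex $Z(\ga)_d$ is the
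complex of maps $v^d\Delta_\ga\to Z$. It is thus a complex over $\Lambda_\ga$,
and the $t_i$ act through $\Lambda_\ga$. So it is equivalent to a finite free
complex. Replace $Z$ by the cone of the evaluation map
$$
v^d\Delta_\ga\otimes_{\Lambda_\ga}Z(\ga)_d\longrightarrow Z .
$$
This attaches finitely many modules $v^dX_\delta$ with $\delta\preceq\ga$. By
\eqref{eq.standard}, the new cone vanishes in degree $d$ on $\ga$ and on all
earlier multicurves. The end of the list defines $X^{(d)}$.

We claim that $Z$ now vanishes in degree $d$ on every multicurve. If not, take
a counterexample $\ga$ that is minimal for $\preceq$. Then
$\a_0\|\ga\|>2\pi d$. Choose calibrated walls for $\ga$. By Proposition
\ref{prop.degree}(c), $X_N(B\ga)$ vanishes in degree $d$. Each attached module
has $\|\delta\|<\|\ga\|$, so for some $i$ we have
$$
|\omega_i(\delta_i)|\le\|\delta_i\|<\|\ga_i\|=m_in_i .
$$
Hence Proposition \ref{prop.degree}(b) applies to it. So $Z(B\ga)$ vanishes in
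degree $d$, which contradicts Lemma \ref{lem.test}. This proves the first part
of the theorem.

It remains to prove \eqref{eq.cellcount}. For a multicurve $\ga$ put
$$
f(\ga)=D_{X_N}(\ga)-\sum_\delta g_\delta D_{X_\delta}(\ga)\in\BZ[[v]] .
$$
By Proposition \ref{prop.limit},
\begin{equation}
\label{eq.f}
f(\ga)=\sum_\eta\br\ga_\eta
\Bigl(\bar I^\eta_\calT-\sum_\delta g_\delta\br\delta_\eta\Bigr),
\end{equation}
and an inessential circle multiplies each $D_X$ by $[2]$. The map
$X^{(d)}(B\ga)\to X_N(B\ga)$ is an equivalence in degrees at most $d$, and
ranks are additive. So Proposition \ref{prop.fg} gives
$f(B\ga)\equiv0\pmod{v^{d+1}}$. By the first statement of Lemma \ref{lem.test},
and induction on $d$ and on $\ga$, we get $f=0$. Finally, the bracket in
\eqref{eq.f} is even in each $\eta_i$, and the matrix $\br\ga_\eta$ is
triangular with respect to $\preceq$. So the bracket vanishes for all $\eta$.
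\qed

\subsection{The solid torus}

Let $W$ be the union of the filling solid tori. The next lemma is a form of
Rozansky's computation for $S^1\times S^2$ \cite{R2}.

\begin{lemma}
\label{lem.solid}
For a multicurve $\delta$, the complex $C(W;\delta)$ is locally finite. It
vanishes in degrees below $-\sum_i\|\delta_i\|/\|\mu_i\|$, and its Euler
characteristic is $\sum_\eta K(\eta)\br\delta_\eta$.
\end{lemma}

\begin{proof}
By (B1) we may assume $r=1$. Let $\delta$ have $m$ components, each of which
meets a meridian disc minimally in $k$ points. Cut along the disc. If $k=0$ the
complex is $V^{\otimes m}$, and the claims are clear.

If $k>0$, we get the Hochschild complex of the category of the disc, twisted by
a rotation of order $k$. It is locally finite and nonnegatively graded. Its
Euler characteristic is the number of crossingless matchings of $mk$ points
that are fixed by the rotation. This number is
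$$
\binom m{m/2}-\binom m{m/2-1},\qquad
\binom m{m/2}+\binom m{(m-1)/2},\qquad
\binom m{m/2}
$$
for $k=1$, $k=2$ and $k\ge3$ respectively, where binomials with nonintegral
entries are zero. For $k=1$ this is the Catalan number. For $k\ge2$, pass to
the quotient disc; an arc can pass through the center only if $k=2$. In each
case the number equals $\sum_\eta K(\eta)\br\delta_\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

By (B3), $C(M;\emptyset)\simeq X_N\otimes_\calC C(W;-)$. By Theorem
\ref{thm.cells}, this complex is built from complexes $v^dC(W;\delta)$,
finitely many for each $d\ge0$. By \eqref{eq.cellbound} and Lemma
\ref{lem.solid}, each of them vanishes in degrees below $\epsilon d$, where
$$
\epsilon=1-\frac{2\pi}{\a_0\min_i\|\mu_i\|}>0 .
$$
So only finitely many contribute to each degree, and none contributes to a
negative degree. This proves the finiteness. By Lemma \ref{lem.solid} and
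\eqref{eq.cellcount},
$$
I_M=\sum_\delta g_\delta\sum_\eta K(\eta)\br\delta_\eta
=\sum_\eta K(\eta)\,\bar I^\eta_\calT .
$$
The exchange of sums is valid, and the last series converges, because the term
$(\delta,\eta)$ has degree at least $\epsilon\a_0\|\delta\|/2\pi$ and is zero
unless $\|\eta\|\le\|\delta\|$. \qed

\subsection{Surgeries on the $4_1$ knot}
\label{sub.41}

The complement of $4_1$ consists of two regular ideal tetrahedra, so we can
take $\a_0=\pi/3$. A slope is long exactly when its norm exceeds $6$. The cusp
is tiled by unit equilateral triangles, and the meridian and longitude are the
translations by $1$ and $2\sqrt{-3}$. So the slope $a/b$ has norm
$$
\max\{4|b|,\ |a|+2|b|\}.
$$
This is at most $6$ only for the slopes $\infty,0,\pm1,\pm2,\pm3,\pm4$, which
are precisely the exceptional ones \cite{Th}. Thus Theorem \ref{thm.main}
applies to every hyperbolic surgery on $4_1$.

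The slope $4$ has $\a_0\|\mu\|=2\pi$. The filled manifold is irreducible and
contains an incompressible torus. Unions of different numbers of parallel
copies of this torus are linearly independent in the skein module \cite{AF}.
So $\calH_{0,0}$ is infinite dimensional, and the strict inequality in Theorem
\ref{thm.main} is needed.

\appendix

\section{The limit of the state sum}
\label{sec.limit}

Here we evaluate \eqref{eq.D}. For $\Ga=\emptyset$ this is the computation of
\cite{FKB,GV}. For an arbitrary curve $\Ga\subset T$, define $\br\Ga_\eta$ by
deleting the inessential components and multiplying by $[2]$ for each.

\begin{proposition}
\label{prop.limit}
The limits in \eqref{eq.D} exist, and
$$
D_{X_N}(\Ga)=\sum_\eta\br\Ga_\eta\,I^\eta_\calT,\qquad
D_{X_\delta}(\Ga)=\sum_\eta\br\Ga_\eta\,\br\delta_\eta .
$$
\end{proposition}

\begin{proof}
We use \eqref{eq.TV}. We may assume that $\Ga$ is normal in the triangulation
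of $T$. We write $\sim$ for equality up to a relative error that tends to zero
$v$-adically as all $k_i\to\infty$, the error being measured against the bound
(P4). These bounds add up to at least $-C$, by Lemma \ref{lem.deep}. So the
errors disappear in the limit. Let $Y=N$.

\smallskip\noindent\textbf{Step 1: faces.}
Fuse the points on the short sides of a face, one at a time, into adjacent long
sides. Each fusion changes a color by $+1$ or $-1$, and the sequences of signs
index an orthogonal basis. Record each sign as a coorientation of $\Ga$ at that
point: towards the long side for $-1$, and away from it for $+1$.

Two orders of fusion are related by moves of two kinds. One fuses the last
point into the other adjacent long side. The other exchanges two consecutive
fusions. A move acts nontrivially only on planes spanned by two diagrams, one
for each of two coorientations, and the two bases of such a plane are the two
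Gram--Schmidt orthogonalizations of these diagrams. The union of the two
diagrams contains a spiral, and so has at least $\min k_i-O(1)$ fewer circles
than the double of either one. So all the transition matrices tend to the
identity, when indexed by coorientations.

A bubble of sign $+1$ evaluates to $1$. A bubble of sign $-1$ evaluates to
$[a+1]/[a]\sim v^{-1}$. By the formula for the theta graph \cite{KL}, every
basis vector of a face with $2\ell$ boundary points has squared norm
$\sim v^{-\ell}(q)_\infty/(1-q)$.

\smallskip\noindent\textbf{Step 2: tetrahedra.}
In a tetrahedron, fuse both ends of each arc of $\Ga$ into the edge whose corner
it cuts off. Each arc becomes a bubble, which vanishes unless the
coorientations at its ends agree. So only coorientations of the whole of $\Ga$
contribute to the limit. We identify them with orientations.

What remains is a tetrahedral network with modified colors $w'_e$. Write these
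as the weights of a formal sum of $y_1,\dots,y_4$ triangles and $x_1,x_2,x_3$
quadrilaterals, with $\nu$ discs in all. Put $Q(x)=x_1x_2+x_2x_3+x_3x_1$. The
formula of \cite{KL} for this network reads
$$
\frac{v^{-\nu}}{1-q}\sum_{m\in\BZ}v^mq^{\frac12Q(x+m)}\,
\frac{(q)_{\nu-m+1}\prod_{i,j}(q)_{y_i+x_j}}
{\prod_i(q)_{y_i-m}\prod_j(q)_{x_j+m}\prod_e(q)_{w'_e}},
$$
where $x+m=x+(m,m,m)$. Garoufalidis and van der Veen \cite{GV} proved that
$$
J(x)=(q)_\infty\sum_{m\in\BZ}\frac{v^mq^{\frac12Q(x+m)}}{\prod_j(q)_{x_j+m}} .
$$
So the network is $\sim v^{-\nu}J(x)(q)_\infty^2/(1-q)$.

Also $[w_e+1]\sim v^{-w_e}/(1-q)$. There are as many edges as tetrahedra, and
twice as many faces. So the powers of $1-q$ and of $(q)_\infty$ cancel. The
limit of the term of a given orientation is $v^{-\chi'}\prod J(x^\Delta)$, where
$$
\chi'=\sum_ew_e-\sum_{\text{faces}}\ell+\sum_\Delta\nu
+\#\{\text{arcs of sign }-1\}.
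$$

\smallskip\noindent\textbf{Step 3: the range of summation.}
For a short side $b$, count the formal normal arcs parallel to $b$, using the
colors $w'$ of either adjacent tetrahedron. The two counts differ by the signed
number of strands of $\Ga$ that cut off opposite ends of $b$ in the two adjacent
triangles. These signed numbers form a 1-cycle homologous to the oriented curve
$\Ga$: it is the path through the corners that $\Ga$ cuts off.

So the triangle coordinates form a 2-chain on $T$, whose boundary is the
difference between this cycle and the 1-chain of the quadrilaterals. Therefore
$S=(x^\Delta)$ is a $Q$-normal class with $\pt S=[\Ga]$, up to an overall sign
convention which does not affect the result. Conversely, let $S$ be such a
class. The equations have an integer solution for the triangle coordinates,
unique up to a constant on each $T_i$. Undoing the fusions gives a weight $w$,
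unique modulo the $\la_i$. So, for a fixed orientation, the terms correspond
bijectively to those of \eqref{eq.index} with $\eta=[\Ga]$.

\smallskip\noindent\textbf{Step 4: the exponent.}
Distribute $\chi'$ among the tetrahedra. Give each one half of each of its
faces, and the fraction $\beta/2\pi$ of each of its edges, with $\beta$ as in
Section \ref{sub.GY}. A triangle contributes $0$, and a quadrilateral contributes
$-\beta/\pi$, where $\beta$ is the angle at the edges that it misses. An arc of
$\Ga$ of sign $\mp1$ at a corner of angle $\beta$ contributes $\pm\beta/2\pi$.
So $\chi'-\chi(S)$ is the rotational holonomy of $\Ga$ divided by $2\pi$. This
is $0$ for an essential component, and $\pm1$ for the two orientations of an
inessential one. Summing over the orientations gives the first formula.

\smallskip
For $Y=T\times I$, fuse the strands of both $\Ga$ and $\delta$ in the same way.
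Each rectangle and each prism reduces to a single colored circle, and the
powers of $1-q$ cancel because $\chi(T)=0$. A term is nonzero exactly when the
modified colors in each prism agree. This says that the coboundary of $w$ is, up
to sign, the sum of the cocycles dual to the cooriented curves $\Ga$ and
$\delta$. There is one solution modulo the $\la_i$ if their classes cancel, and
none otherwise. The exponent is computed as in Step 4, using the same angles.
This gives the second formula.
\end{proof}

\end{document}
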